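\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^4}
\newcommand{\Rp}{\mathcal{R}_+}
\newcommand{\Rc}{\mathcal{R}_+^{\rm cf}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\tM}{\tilde M}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mob}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dev}{dev}

\title[Retracting onto conformally flat metrics]{Retracting three-manifolds of positive scalar curvature onto conformally flat ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

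\begin{document}

\begin{abstract}
We prove that the space of locally conformally flat metrics of positive scalar curvature on a closed orientable 3-manifold is empty or contractible. This answers a question of Bamler and Kleiner. When the fundamental group is not virtually cyclic, we show that the space of all metrics of positive scalar curvature deformation retracts onto this subspace, equivariantly under the diffeomorphism group. As an application, the moduli space has the homotopy type of a finite-dimensional space of Kleinian groups. The main tool is a flow that lengthens all closed geodesics of a Kleinian group whose limit set has dimension less than one.
\end{abstract}

\maketitle

\section{Introduction}

The global study of conformally flat manifolds began in 1949 with a theorem of N. Kuiper:

\begin{thm*}[\cite{Ku}]
A closed, simply connected, locally conformally flat manifold of dimension $n\geq 3$ is conformally diffeomorphic to the round sphere.
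\end{thm*}

Once a fundamental group is allowed there are many more examples. Every connected sum of spherical space forms and copies of $S^2\times S^1$ carries locally conformally flat metrics of positive scalar curvature. By the work of G. Perelman \cite{Pe}, these are all the closed orientable 3-manifolds that admit positive scalar curvature. One is led to ask how much of the space of positive scalar curvature metrics is seen by the conformally flat ones.

Throughout the paper $M$ is a closed, connected, orientable 3-manifold. We write $\Rp(M)$ for its space of metrics of positive scalar curvature and $\Rc(M)$ for the subspace of locally conformally flat metrics, both with the $C^\infty$ topology.

F. C. Marques \cite{Ma} proved that the moduli space $\Rp(M)/\Diff(M)$ is path-connected when it is nonempty. He did so by deforming each metric to a special element of $\Rc(M)$. R. Bamler and B. Kleiner \cite{BK} then proved that $\Rp(M)$ is empty or contractible, and that compact families of metrics can be deformed into $\Rc(M)$. They asked whether $\Rc(M)$ is itself always empty or contractible \cite[Question 1.8]{BK}. We prove that it is, and that the deformation can be made for all metrics at once in a natural way.

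\begin{mainthm}
Suppose that $\Rp(M)\neq\emptyset$.
\begin{itemize}
\item[a)] The space $\Rc(M)$ is contractible.
\item[b)] If $\pi_1(M)$ is not virtually cyclic, there is a strong deformation retraction of $\Rp(M)$ onto $\Rc(M)$ that commutes with the action of $\Diff(M)$.
\end{itemize}
\end{mainthm}

Part (b) passes to the quotient. Let $\mathcal K(M)$ be the space of conjugacy classes of convex cocompact subgroups of $\Mob(S^3)$ whose limit set has dimension less than $1/2$ and which act freely on their domain of discontinuity, with quotient diffeomorphic to $M$. It is a quotient of an open subset of the finite-dimensional manifold $\Hom(\pi_1(M),\Mob(S^3))$.

\begin{cor}\label{moduli}
If $\Rp(M)\ne\emptyset$ and $\pi_1(M)$ is not virtually cyclic, the moduli space $\Rp(M)/\Diff(M)$ is homotopy equivalent to $\mathcal K(M)$.
\end{cor}

Both parts come from a more general statement. Let a compact Lie group $G$ act smoothly and effectively on $M$, not necessarily preserving the orientation. Let $\Cs_s(M,G)$ be the space of $G$-invariant conformal classes that are uniformized by a convex cocompact group with limit set of dimension less than $s$ (see Section \ref{conformal}). Positive scalar curvature corresponds to $s=1/2$.

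\begin{thm}\label{general}
Suppose that $\Rp(M)\neq\emptyset$ and that $\pi_1(M)$ is not virtually cyclic. Then $\Cs_s(M,G)$ is nonempty and contractible for every $G$ and every $0<s\leq 1$. In particular, the $G$-invariant metrics in $\Rc(M)$ form a nonempty contractible space.
\end{thm}

{\it Remark:} The manifolds left out of part (b) and of Theorem \ref{general} are the spherical space forms, $S^2\times S^1$ and $\re P^3\#\re P^3$. For them we prove only part (a). Applied to an orientation cover, Theorem \ref{general} extends part (a) to nonorientable manifolds whose fundamental group is not virtually cyclic.

The question of Bamler and Kleiner was answered recently by J. Deng \cite{De} for finite fundamental groups and for $S^2\times S^1$. In those cases every conformal class in question contains a round or a cylindrical metric. The contractibility of $\Rp(M)$ was extended to manifolds with boundary by A. Carlotto and C. Li \cite{CaL}, and to invariant metrics by T.-K. A. Chow and Y. Li \cite{CL}. We use results of \cite{BK} and \cite{CL} as input, and we do not give new proofs of them. Y. Hou \cite{Ho} has studied the related problem of when a single Kleinian group of small dimension is a classical Schottky group; we do not rely on that work.

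The difficulty is that the Ricci flow does not preserve local conformal flatness. We replace it by a finite-dimensional flow on holonomy representations. This flow is built from infinitesimal strip deformations, which were introduced for hyperbolic surfaces by W. Thurston \cite{Th} and developed by J. Danciger, F. Gu\'eritaud and F. Kassel \cite{DGK}. To control it we use short graphs and folding, in the manner of I. Kapovich and R. Weidmann \cite{KW} and J. Souto \cite{So}. The topological part adapts the surgery on sphere systems of A. Hatcher \cite{Ha} and of R. Boyd, C. Bregman and J. Steinebrunner \cite{BBS}.

Section \ref{outline} gives an overview of the argument. Section \ref{spheres} deals with systems of spheres, Section \ref{conformal} with uniformization, and Section \ref{sums} with conformal connected sums. In Sections \ref{trees} and \ref{flow} we construct the flow, and in Section \ref{necks} we describe the necks that it produces. Theorem \ref{general} and part (a) are proved in Section \ref{proofs}. Part (b) and Corollary \ref{moduli} are proved in Section \ref{applications}.

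\section{Outline of the proof of the Main Theorem}\label{outline}

A metric in $\Rc(M)$ determines a convex cocompact group of isometries of $\Hy$ whose limit set $\Lambda\subset S^3$ has dimension less than $1/2$. The conformal factor ranges over a convex set, so it is enough to contract families of conformal classes.

Since $\dim\Lambda<1$, almost every round sphere about a given point misses $\Lambda$. Such a sphere bounds a hyperplane in $\Hy$, and inserting an infinitesimal strip along the hyperplane lengthens every geodesic that crosses it. The hyperplanes will in general intersect each other, so no finite strips can be inserted. Infinitesimally, however, the deformations can be added. We obtain a vector field on the space of representations along which every translation length $\ell$ satisfies
$$
\ell\leq \frac{d\ell}{dt}\leq C\ell .
$$
The key point is that $C$ can be chosen independent of time, so that the flow exists forever.

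After a long time the manifold is a conformal connected sum of spherical pieces joined by long round necks. The necks are canonical, but their number and position vary within a family. We therefore cover the parameter space by small sets, on each of which a fixed system of cylinders is conformally standard. The conformal classes for which a given system is standard form a weakly contractible space, by the generalized Smale conjecture. The systems themselves can be contracted by surgery. Together these two facts contract the family.

The whole argument can be carried out in the presence of a compact group of symmetries. Part (b) then follows from the slice theorem and equivariant extension theory.

\section{Sphere systems}\label{spheres}

In Sections \ref{spheres}--\ref{necks} we make the assumptions of Theorem \ref{general}. Put $\pi=\pi_1(M)$, and let $\Gamma$ be the group of all lifts of elements of $G$ to the universal cover $\tM$. It is a Lie group acting properly on $\tM$. It contains $\pi$ as a discrete, cocompact, normal subgroup, which is centralized by the identity component $\Gamma^0$. Since $\pi$ is a free product of finite and infinite cyclic groups, it has a free subgroup $F$ of finite index and rank $k\geq2$. We fix $F$, and we measure distances and areas in $\tM$ with a $\Gamma$-invariant metric.

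A {\it system} is a locally finite, $\Gamma$-invariant family $\Sigma$ of disjoint embedded 2-spheres in $\tM$ such that:
\begin{itemize}
\item[1)] the spheres have a $\Gamma$-invariant co-orientation,
\item[2)] the components of the complement, called {\it pieces}, are relatively compact.
\end{itemize}
The dual graph of $\Sigma$ is a tree, on which $\Gamma$ acts with compact stabilizers and finite quotient. The {\it valence} $V$ of $\Sigma$ is the largest valence of this tree.

A {\it collared system} $\Psi$ of {\it length} $m$ is a system together with disjoint collars $\psi:S^2\times[0,m]\to\tM$ on the positive sides of its spheres. We require that $\Gamma$ permute the collars up to the action of $O(3)$ on $S^2$. By uniformization and the normal exponential map, every system has collars of any length inside any invariant neighborhood.

\begin{lem}\label{existence}
There exists a system. The group $\Gamma^0$ is trivial or a circle.
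\end{lem}

\begin{proof}
We use the following theorem of Meeks and Yau \cite{MY}. For any metric on $M$, the $\pi$-module $\pi_2(M)$ is generated by finitely many maps of $S^2$, each of least area outside the submodule generated by the previous ones. Their images are embedded spheres or projective planes, and any two images, from the same or from different such collections, are equal or disjoint.

Take a $G$-invariant metric, and let $P$ be one of these surfaces. Its $G$-translates are equal or disjoint. If $H$ is the stabilizer of $P$ in $G^0$, the closed manifold $G^0\times_HP$ therefore injects into $M$. If $H\neq G^0$, invariance of domain shows that $M$ fibers over a circle with fiber $P$, so $\pi$ is virtually cyclic. Hence $G^0$ preserves $P$. The translates of the surfaces thus lift to a locally finite invariant family of disjoint spheres, which generate $H_2(\tM)$.

Let $\hat W$ be a complementary component with its boundary spheres capped off. It is simply connected, and $H_2(\hat W)=0$. If it were noncompact, it would be contractible, and its stabilizer in $F$ would act on it freely and cocompactly. This is impossible for a free group. Replacing each sphere by the boundary of an invariant tubular neighborhood, co-oriented outwards, we obtain a system.

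The group $\Gamma^0$ acts effectively on each sphere, so it is trivial, a circle, or $SO(3)$. In the last case the orbit space would be one-dimensional and $\tM$ would have at most two ends.
\end{proof}

A {\it labelling} of a finite simplicial complex assigns to each vertex $v$ a collared system $\Psi_v$, in such a way that adjacent vertices have disjoint collars.

\begin{lem}\label{surgery}
Every nonempty labelled complex $K$ is contained in a contractible finite labelled complex. The lengths of the collars at the new vertices can be chosen arbitrarily large.
\end{lem}

\begin{proof}
We label new vertices by systems without collars, keeping adjacent labels disjoint, and we choose thin collars for them at the end.

Suppose that a system $\Sigma'$ is disjoint from the labels of $v$ and of all its neighbors. Attach the cone over the closed star of $v$, with apex $v'$ labelled by $\Sigma'$. The result deformation retracts onto $K$, and also onto the copy of $K$ in which $v'$ takes the place of $v$. We call this {\it replacing} $v$, and we continue with the new copy. It suffices to reach a copy all of whose labels are disjoint from one system $S$. The cone over that copy, with apex labelled by $S$, then makes the union contractible.

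First replace each vertex by a parallel system just outside its collars. Denote the current labels by $\Sigma_v$. Take any collared system. By Sard's theorem, the spheres $\psi(S^2\times\{t\})$ form, for almost every $t$, a system $S$ transverse to all the $\Sigma_v$. We argue by induction on the total number of $\Gamma$-orbits of circles in the intersections $S\cap\Sigma_v$.

Among all discs in $S$ bounded by these circles, let $D$ have least area, and say $\partial D\subset\Sigma_v$. The interior of $D$ misses $\Sigma_v$ and the labels of its neighbors, since otherwise it would contain a smaller disc. Distinct translates of $D$ therefore have disjoint interiors. They cannot share their boundary either, because they would then lie on opposite sides of $\Sigma_v$, and the co-orientation is invariant.

Push $\Sigma_v$ off itself to the side of $D$, and compress it equivariantly along all translates of $D$. We get a co-oriented invariant family $\Sigma'$ of spheres, disjoint from $\Sigma_v$ and from the neighboring labels. Each of its pieces lies in an old piece with finitely many 2-handles attached, so $\Sigma'$ is a system. Replacing $v$ by means of $\Sigma'$ removes one orbit of circles.
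\end{proof}

\section{Conformal deformations}\label{conformal}

We abbreviate $\Mob=\Mob(S^3)={\rm Isom}(\Hy)$, and let $\Hom(\Gamma,\Mob)$ be the space of continuous homomorphisms. A tangent vector $\dot\sigma$ is recorded by the cocycle $u(\gamma)=\dot\sigma(\gamma)\sigma(\gamma)^{-1}$, with values in the Killing fields of $\Hy$.

\begin{lem}\label{smooth}
The space $\Hom(\Gamma,\Mob)$ is a manifold, and every continuous cocycle is tangent to it.
\end{lem}

\begin{proof}
For a compact Lie group $H$, the space $\Hom(H,\Mob)$ is a discrete union of conjugacy classes and every cocycle is a coboundary. So the lemma holds for $H$, and any smooth $\Mob$-equivariant map to $\Hom(H,\Mob)$ is a submersion. By Lemma \ref{existence}, $\Gamma$ is built from compact groups by finitely many amalgamations and HNN extensions over compact subgroups. Each of these operations forms a transverse fiber product over some $\Hom(H,\Mob)$.
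\end{proof}

A representation $\sigma$ is {\it convex cocompact} if an orbit map $F\to\Hy$ is a quasi-isometric embedding. We write $\Lambda_\sigma$ for its limit set, $\Omega_\sigma=S^3\setminus\Lambda_\sigma$, and $\ell_\sigma(\gamma)$ for the translation length of $\sigma(\gamma)$. We will use these standard facts (see \cite{Su1}, \cite{Su2}, \cite{Iz1}).
\begin{itemize}
\item[1)] There is an equivariant homeomorphism $\xi_\sigma:\partial F\to\Lambda_\sigma$. The action on $\Hy\cup\Omega_\sigma$ is proper. It is cocompact on $\Omega_\sigma$ and on the convex hull of $\Lambda_\sigma$.
\item[2)] The Hausdorff dimension $\delta(\sigma)$ of $\Lambda_\sigma$ equals the exponential growth rate of an $F$-orbit in $\Hy$.
\item[3)] Convex cocompactness is an open condition. As $\sigma\to\rho$ we have $\xi_\sigma\to\xi_\rho$ uniformly, $\ell_\sigma/\ell_\rho\to1$ uniformly on $F\setminus\{1\}$, and $\delta(\sigma)\to\delta(\rho)$.
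\item[4)] The action on the open set $\{(\sigma,z):z\in\Omega_\sigma\}$ is proper, and the quotient maps properly to the parameter space.
\end{itemize}
Since $\Gamma^0$ centralizes $F$, the group $\sigma(\Gamma^0)$ fixes $\Lambda_\sigma$ and its convex hull pointwise.

A $G$-invariant, locally conformally flat class $c$ has a developing map $\dev:\tM\to S^3$, unique up to $\Mob$, and a holonomy $\sigma\in\Hom(\Gamma,\Mob)$. We say that $c\in\Cs_s=\Cs_s(M,G)$ if $\sigma$ is convex cocompact, $\delta(\sigma)<s$, and $\dev$ is a diffeomorphism onto $\Omega_\sigma$. We topologize conformal classes through their representatives $g_c$ with a fixed $G$-invariant volume density.

The next result holds for any fundamental group. It combines theorems of Schoen and Yau \cite{SY} (see \cite{LUY} for low dimensions), Izeki \cite{Iz2} and Nayatani \cite{Na}.

\begin{thm}\label{uniformization}
A locally conformally flat class on a closed 3-manifold contains a metric of positive scalar curvature if and only if its developing map is a diffeomorphism onto the domain of discontinuity of a convex cocompact group whose limit set has dimension less than $1/2$.
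\end{thm}

\begin{cor}\label{product}
The space of $G$-invariant metrics in $\Rc(M)$ is homeomorphic to $\Cs_{1/2}\times\mathcal P$, where $\mathcal P$ is the convex set of positive invariant smooth functions.
\end{cor}

\begin{proof}
For $c\in\Cs_{1/2}$, the conformal Laplacian $L_c=-8\Delta_{g_c}+R_{g_c}$ is invertible, and its inverse preserves positivity. The homeomorphism is $(c,f)\mapsto(L_c^{-1}f)^4g_c$.
\end{proof}

Fix a chart centered at a point of $\tM$. A developing map $f$, with values in $\re^3\cup\{\infty\}$, is {\it normalized} if $f(0)=0$, the matrix $df(0)$ is symmetric and positive definite of determinant one, and $\det df$ has a critical point at $0$. The second condition fixes the linear part of a M\"obius map and the third fixes its special conformal part. So every locally conformally flat class has exactly one normalized developing map, and it depends continuously on the class.

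\begin{prop}\label{bundle}
The space $\Cs_s$ is an absolute neighborhood retract. Any compact family in $\Cs_s$ has a continuous family of holonomies. Any homotopy of these holonomies through convex cocompact representations with $\delta<s$ lifts to a homotopy in $\Cs_s$.
\end{prop}

\begin{proof}
Let $\mathcal D_s$ be the metrizable space of developing maps of elements of $\Cs_s$. Normalization gives a section of $\mathcal D_s\to\Cs_s$. By fact (4) and Lemma \ref{smooth}, a $\Gamma$-invariant connection trivializes the family of domains $\Omega_\sigma$ locally and equivariantly. Hence the holonomy map makes $\mathcal D_s$ a fiber bundle over a union of components of the manifold $\{\delta<s\}$. The fiber is the group of diffeomorphisms of $\tM$ that commute with $\Gamma$. This gives the lifting property. It also shows that $\mathcal D_s$ is a Fr\'echet manifold, hence an absolute neighborhood retract \cite{Pal}, and so is its retract $\Cs_s$.
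\end{proof}

\section{Connected sums}\label{sums}

We will need the Smale conjecture in the following form. It is due to Bamler and Kleiner for free actions \cite[Theorem 1.2]{BK}, and to Chow and Li in general (see Corollary 1.1 of \cite{CL} and its proof in Section 5 there).

\begin{thm}\label{smale}
If a compact group acts orthogonally on $S^3$, the space of invariant metrics of constant curvature one is contractible.
\end{thm}

\begin{lem}\label{sphere}
Let a compact Lie group $H$ act smoothly and effectively on $S^3$. Suppose that $H$ is finite, or that $H^0$ is a circle with a fixed point. Then the space $\mathcal E$ of $H$-invariant, locally conformally flat classes is nonempty and contractible.
\end{lem}

\begin{proof}
We first conjugate the action to an orthogonal one. For finite $H$ this is a theorem of Dinkelbach and Leeb \cite{DL}. Otherwise, by the classification of circle actions \cite{Ra}, we may assume that $S^3=\{|z|^2+|w|^2=1\}$ and that $H^0$ rotates $w$. Each $h\in H$ normalizes $H^0$, so it has one of the forms
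$$
(z,w)\mapsto(f_h(z),\lambda_h(z)w),\qquad (z,w)\mapsto(f_h(z),\lambda_h(z)\bar w),
$$
where $f_h$ is a diffeomorphism of the closed disc and $\lambda_h$ is smooth and nowhere zero.

Every diffeomorphism of the disc lifts to a map of the first form, and finite group actions on the disc are smoothly conjugate to orthogonal ones. So we may assume that $f_h\in O(2)$ and $|\lambda_h|=1$. Average the forms $\pm h^*(d\arg w)$ over $H$, using the minus sign for the second form. The result is $d\arg w+d\varphi$, with $\varphi$ a smooth function on the disc. After conjugation by $(z,w)\mapsto(z,e^{i\varphi(z)}w)$, the form $d\arg w$ is invariant up to sign. Then every $\lambda_h$ is constant, and the action is orthogonal.

Now fix an invariant smooth measure on $S^3$. By Kuiper's theorem and the conformal barycenter \cite{DE}, each class in $\mathcal E$ contains exactly one metric of curvature one for which this measure has its center of mass at the origin. This metric is invariant and depends continuously on the class. So $\mathcal E$ is a retract of the space in Theorem \ref{smale}.
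\end{proof}

The next lemma is a variant of the rounding arguments in \cite{BK}.

\begin{lem}\label{balls}
In the setting of Lemma \ref{sphere}, let $b_j:\overline{B_1}\to S^3$ be finitely many disjoint embeddings of the closed Euclidean unit ball, permuted by $H$ up to $O(3)$. Then the space $\mathcal E_1\subset\mathcal E$ of classes for which all $b_j$ are conformal is nonempty and weakly contractible.
\end{lem}

\begin{proof}
Let $x\mapsto c_x$ be a map $(D^n,\partial D^n)\to(\mathcal E,\mathcal E_1)$, with $n\geq0$. By Lemma \ref{sphere} it suffices to deform it, as a map of pairs, into $\mathcal E_1$.

Let $f_x$ be the normalized developing map of $c_x$ in the chart $b_j$. By uniqueness, it commutes with the orthogonal action of the stabilizer of the ball, and it is the identity if $c_x\in\mathcal E_1$. The maps $f_{x,t}=(1-t)\,{\rm id}+tf_x$ fix $0$ and have positive definite derivative there, so they embed a ball of uniform size.

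Cut off, by a radial function, the vector field that generates $f_{x,t}^{-1}$. We get equivariant isotopies $\theta_{x,t}$ of $S^3$ that agree with $f_{x,t}^{-1}$ near the centers and are trivial for $x\in\partial D^n$. For some $\varepsilon>0$, all $b_j|_{B_\varepsilon}$ are conformal for all the classes $\theta_{x,1}^*c_x$.

Finally, let $\phi_t$ be an equivariant flow on $S^3$ with $\phi_t(b_j(y))=b_j(e^{-t}y)$ for $t\geq0$. Pulling back by $\phi_t$ preserves $\mathcal E_1$, and for $e^{-t}<\varepsilon$ it takes every $\theta_{x,1}^*c_x$ into $\mathcal E_1$.
\end{proof}

For a collared system $\Psi$, let $\Ac(\Psi)$ be the space of $G$-invariant, locally conformally flat classes for which all the collars are conformal. Here $S^2\times[0,m]$ has the product metric of radius one. In the next proposition the length may vary from one orbit of collars to another.

\begin{prop}\label{carrier}
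The space $\Ac(\Psi)$ is nonempty and weakly contractible.
\end{prop}

\begin{proof}
Let $W$ be a component of the complement of the collars. Add to it the adjacent collars. Identify each of them conformally with a shell $\{e^{-m}\leq|y|\leq1\}$, with $W$ on the outside, and fill in the ball. The result $\hat W$ is closed and simply connected, hence a 3-sphere. The stabilizer of $W$ acts on it as in Lemma \ref{balls}, by Lemma \ref{existence}.

An element of $\Ac(\Psi)$ amounts to an invariant class on $\hat W$ that is standard on the balls, for one $W$ in each $\Gamma$-orbit. So $\Ac(\Psi)$ is a finite product of spaces $\mathcal E_1$.
\end{proof}

\begin{lem}\label{long}
If $\Psi$ has length $m$ and valence $V$, with $sm>\log V$, then $\Ac(\Psi)\subset\Cs_s$.
\end{lem}

\begin{proof}
Let $c\in\Ac(\Psi)$. By Kuiper's theorem for $\hat W$, the developing map embeds each $W$, together with its collars, as the complement of finitely many disjoint round balls. Each collar becomes a round shell. By induction along the dual tree, $\dev$ is injective.

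The shells bound disjoint slabs of width $m$ in $\Hy$, and the complementary regions correspond to the vertices of the tree. If $o$ lies in the region of $W$, then $d(o,\sigma(\gamma)o)$ is at least $m$ times the distance from $W$ to $\gamma W$ in the tree. Thus $\sigma$ is convex cocompact and $\delta(\sigma)\leq(\log V)/m<s$.

The action on the image of $\dev$ is proper and cocompact, so this image is open and closed in $\Omega_\sigma$. Since $\delta(\sigma)<1$, the set $\Omega_\sigma$ is connected.
\end{proof}

\section{Taut trees}\label{trees}

Fix a basis of $F$. Let $|\gamma|$ denote word length and $\|\gamma\|$ the length of a cyclic reduction. Given $a>0$, we consider representations of $F$ that satisfy
\begin{equation}\label{lower}
\ell_\sigma(\gamma)\geq a\|\gamma\|\qquad\text{for all }\gamma\in F.
\end{equation}
Every compact family of convex cocompact representations satisfies (\ref{lower}) for some $a$.

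\begin{lem}\label{cyclic}
Suppose that $\sigma$ satisfies (\ref{lower}), and that the basis moves $o\in\Hy$ by at most $B$. Then $d(o,\sigma(\gamma)o)\geq a|\gamma|-B$. Moreover, if $\rho$ is convex cocompact and $\ell_\sigma\geq\ell_\rho$ on $F$, then $\delta(\sigma)\leq\delta(\rho)$.
\end{lem}

\begin{proof}
For every $\gamma$ there is a cyclically reduced word $\gamma'$ that is equal to $\gamma$ or is obtained from it by appending one letter without cancellation. Then $d(o,\sigma(\gamma)o)\geq\ell_\sigma(\gamma')-B$, which gives the first claim. The axis of $\rho(\gamma')$ passes at a bounded distance from $o$, so $\ell_\rho(\gamma')\geq d(o,\rho(\gamma)o)-O(1)$. This gives the second.
\end{proof}

The first claim holds in the same way for a free group of any finite rank.

Consider pairs $(T,\tau)$, where $T$ is a simplicial tree with a free cocompact action of $F$, and $\tau:T\to\Hy$ is a $\sigma$-equivariant map that sends each edge $e$ to a geodesic segment, of length $|e|\geq0$. The {\it total length} is the sum of $|e|$ over the orbits of edges. We call $(T,\tau)$ {\it taut} if all vertices have valence at least 3 and the total length is within 1 of the infimum over all pairs.

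Taut trees exist, because removing vertices of valence 1 or 2 does not increase the total length. The graph $T/F$ has at most $3k-3$ edges. We metrize $T$ by giving $e$ the length $1+|e|$.

Given a sequence of taut trees, we can pass to a subsequence so that the graph $T/F$ is fixed and each of its edges is either {\it short}, with $|e|$ bounded, or {\it long}, with $|e|\to\infty$. A {\it cluster} is a component of the union of the vertices and short edges of $T$.

\begin{prop}\label{taut}
There is a constant $\lambda=\lambda(k,a)$ such that $\tau$ is a $(\lambda,\lambda)$-quasi-isometric embedding whenever $\sigma$ satisfies (\ref{lower}) and $(T,\tau)$ is taut.
\end{prop}

\begin{proof}
Otherwise there is a sequence whose best constants tend to infinity. We pass to a subsequence as above and suppress the index. All bounds below are uniform along the sequence.

{\it Claim 1.} The restriction of $\tau$ to a cluster $Z$ is a uniform quasi-isometric embedding.

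Let $H$ be the stabilizer of $Z$. A spanning tree of $Z/H$ gives a basis $h_1,\dots,h_q$ of $H$ that moves a vertex $z$ a bounded distance, and $Z$ is uniformly quasi-isometric to $H$. By (\ref{lower}), the numbers $\|h_i\|$ and $\|h_ih_j\|$ are bounded. Hence the axes of the $h_i$ in the Cayley tree of $F$ pass at a bounded distance from each other, and so from a common vertex. Up to conjugation, there are thus only finitely many possible tuples $(h_1,\dots,h_q)$.

Finitely generated subgroups of $F$ are undistorted. So $\sigma|_H$ satisfies (\ref{lower}) with respect to this basis, with a uniform constant. The claim follows from Lemma \ref{cyclic}. In particular, $\tau(Z)$ is uniformly quasiconvex.

{\it Claim 2.} Let $e=[v,w]$ be a long edge with $v\in Z$. For $z\in Z$ and $p\in\tau(e)$,
$$
d(\tau w,\tau z)\geq|e|+d(\tau v,\tau z)-O(1),\qquad d(p,\tau Z)\geq d(p,\tau v)-O(1).
$$

If $z$ is a vertex, we can slide the end $v$ of $e$ equivariantly through $Z$ to $z$. This gives another tree, so tautness implies $d(\tau w,\tau z)\geq|e|-1$. Thus $\tau v$ is, up to a bounded error, a point of the quasiconvex set $\tau(Z)$ nearest to $\tau w$. Both inequalities follow.

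{\it Claim 3.} If $e'=[v',w']$ is another long edge with $v'\in Z$, then
$$
d(\tau w,\tau w')\geq|e|+d(\tau v,\tau v')+|e'|-O(1).
$$

By Claim 2 and hyperbolicity, this holds when $d(\tau v,\tau v')$ exceeds a certain constant. So if the claim fails, $d(\tau v,\tau v')$ is bounded and the segments $\tau(e)$, $\tau(e')$ stay close for an unbounded length. Then there is a constant $B$ with the following property. For every $D$, some term of the sequence has $|e|,|e'|>2D$ and $d(p,p')\leq B$, where $p\in\tau(e)$ and $p'\in\tau(e')$ lie at distance $D$ from $\tau v$ and $\tau v'$.

Suppose that some $\gamma\in F$ takes $(v,w)$ to $(v',w')$. Then $\gamma\neq1$ preserves $Z$, and $\sigma(\gamma)p=p'$. Since $\ell_\sigma(\gamma)\geq a$, the point $p$ is at a bounded distance from the axis of $\sigma(\gamma)$. By Claim 1, that axis is at a bounded distance from $\tau(Z)$. For large $D$ this contradicts Claim 2.

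If there is no such $\gamma$, subdivide $e$ and $e'$ equivariantly at the points $y$ and $y'$ over $p$ and $p'$. The edges $[v,y]$ and $[v',y']$ lie in different orbits. Slide the end $v$ of $[v,y]$ through $Z$ to $v'$, and then on to $y'$. The total length drops by at least $D-B$, which contradicts tautness for large $D$.

By the three claims, $\tau$ takes every geodesic of $T$ that meets at most one cluster to a uniform quasigeodesic. The distance between distinct clusters tends to infinity. The local-to-global principle for quasigeodesics \cite[Chapter 3]{CDP} now shows that $\tau$ is a uniform quasi-isometric embedding, a contradiction.
\end{proof}

Let $v$ be a unit tangent vector of $\Hy$. Choose upper half-space coordinates in which $v$ is the upward vector at height one over the origin. Let $P_v$ be the unit hemisphere and $X_v$ the Killing field of dilations. We say that $v$ is {\it $\eta$-good} if $\Lambda_\sigma$ misses the shell $\{e^{-\eta}\leq|z|\leq e^\eta\}$. A {\it limit line} is a geodesic with both endpoints in $\Lambda_\sigma$.

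\begin{prop}\label{porous}
Given $a>0$ and $s_0<1$, there is $\eta>0$ with the following property. If $\sigma$ satisfies (\ref{lower}) and $\delta(\sigma)\leq s_0$, then every segment of length one in a limit line has an $\eta$-good tangent vector.
\end{prop}

\begin{proof}
Suppose not. After conjugation we have a sequence $\sigma_i$ for which $(0,\infty)$ is a limit line, and the set $\Lambda_\infty$ of accumulation points of the $\Lambda_{\sigma_i}$ meets every sphere $\{|z|=e^t\}$ with $0\leq t\leq1$. Then $\Lambda_\infty$ has positive one-dimensional measure, and the same is true for any subsequence.

Take taut trees $(T_i,\tau_i)$. By Proposition \ref{taut} and the Morse lemma, there are points $y_i\in T_i$ with $\tau_i(y_i)$ bounded. If the distance from $y_i$ to the vertex set is unbounded, then along a subsequence $\Lambda_\infty$ has only two points. So we may take $y_i$ to be a vertex.

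Along a subsequence, we identify the cluster of $y_i$, its stabilizer and its adjacent long edges with fixed combinatorial objects. Call the cluster $Z$ and the stabilizer $H$. Along a further subsequence, the $\sigma_i|_H$ converge to a representation $\sigma_\infty$, the $\tau_i$ converge on $Z$, and each adjacent long edge converges to a geodesic ray. By Proposition \ref{taut}, $\sigma_\infty$ is convex cocompact. Its limit set has at most two points or, by continuity of $\delta$, has dimension at most $s_0$.

A ray in $T_i$ that starts at $y_i$ either stays in $Z$ or leaves it through a long edge, and its image is a uniform quasigeodesic. Therefore $\Lambda_\infty$ is contained in the union of the limit set of $\sigma_\infty$ and the endpoints of countably many rays. Its dimension is less than one, a contradiction.
\end{proof}

\section{The lengthening flow}\label{flow}

Fix $a>0$ and $s_0<1$. Let $\Zc$ be the set of all $\sigma\in\Hom(\Gamma,\Mob)$ that satisfy (\ref{lower}) and $\delta(\sigma)\leq s_0$. It is closed, by Lemma \ref{cyclic} and the continuity of $\delta$. We write $\dot\ell_\sigma(\gamma)$ for the derivative of the translation length along a vector field.

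\begin{lem}\label{field}
There is a constant $C$ such that each $\rho\in\Zc$ has a neighborhood with a smooth vector field along which
\begin{equation}\label{pinch}
\ell_\sigma(\gamma)\leq\dot\ell_\sigma(\gamma)\leq C\ell_\sigma(\gamma)\qquad\text{for all }\gamma\in F.
\end{equation}
\end{lem}

\begin{proof}
Put $\bar\Gamma=\Gamma/\Gamma^0$, which contains $F$ with finite index, and take $\eta$ from Proposition \ref{porous}. There is a universal $\varepsilon>0$ such that a geodesic with a tangent vector $\varepsilon$-close to $v$ crosses $P_v$ within distance one of the base point of that vector. Among the $\eta$-good vectors tangent to limit lines of $\rho$, choose a maximal family $v_1,\dots,v_J$ whose $\bar\Gamma$-orbits are at distance at least $\varepsilon$ from each other. It is finite by cocompactness. Write $P_j=P_{v_j}$ and $X_j=X_{v_j}$.

{\it Counting crossings.} Every segment of length 3 in a limit line crosses some $\rho(\beta)P_j$. On the other hand, a limit line that crosses $\rho(\beta)P_j$ has its endpoints on opposite sides of the corresponding shell. So it crosses at a distance from the base point of $\rho(\beta)v_j$ that is bounded in terms of $\eta$.

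The orbits of the $v_j$ are $\varepsilon$-separated, and nontrivial elements of $F$ move all points by at least $a$. Hence a unit segment is crossed by at most $C_0$ of the hyperplanes, counted as pairs $(\beta,j)$ with $\beta\in\bar\Gamma$. The constant $C_0$ does not depend on $\rho$. For $\gamma\in F\setminus\{1\}$, let $n(\gamma)$ be the number of pairs whose hyperplane crosses the axis of $\rho(\gamma)$, modulo $\langle\gamma\rangle$. Counting over many periods, we get
\begin{equation}\label{count}
\tfrac13\,\ell_\rho(\gamma)\leq n(\gamma)\leq C_0\,\ell_\rho(\gamma).
\end{equation}

{\it The cocycle.} Fix a point $o$ in the convex hull of $\Lambda_\rho$. For $\alpha\in\bar\Gamma$, put $\chi_j(\alpha)=1$ if $\rho(\alpha)o$ lies in the open side of $P_j$ into which $X_j$ points, and $\chi_j(\alpha)=0$ otherwise. Since $\partial P_j$ misses $\Lambda_\rho$, the function $\chi_j$ extends continuously to $\partial F$, and the translates of $P_j$ are locally finite. For any $\sigma$, let $X_j^\sigma$ be the average of $X_j$ under $\Ad\sigma(\Gamma^0)$, and define
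$$
u_\sigma(\gamma)=\sum_{j=1}^J\sum_{\beta\in\bar\Gamma}\big(\chi_j(\beta^{-1}\gamma)-\chi_j(\beta^{-1})\big)\Ad\sigma(\beta)\,X_j^\sigma .
$$
The sum is finite, and its coefficients do not depend on $\sigma$. The substitution $\beta=\gamma_1\beta'$ shows that $u_\sigma(\gamma_1\gamma_2)=u_\sigma(\gamma_1)+\Ad\sigma(\gamma_1)\,u_\sigma(\gamma_2)$. By Lemma \ref{smooth}, $u$ is a smooth vector field.

{\it The derivative of length.} The inner product of a Killing field $X$ with the unit tangent of an oriented line $A$ is constant along $A$; denote it by $\langle X,A\rangle$. If $A_\gamma$ is the axis of $\sigma(\gamma)$, the first variation formula gives $\dot\ell_\sigma(\gamma)=\langle u_\sigma(\gamma),A_\gamma\rangle$.

The number $\langle\Ad\sigma(\beta)X_j^\sigma,A_\gamma\rangle$ depends only on the coset $\langle\gamma\rangle\beta$, and the coefficients telescope over each coset. Also, $\sigma(\Gamma^0)$ fixes every limit line. With $\gamma^\pm\in\partial F$ the fixed points of $\gamma$, we obtain
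\begin{equation}\label{derivative}
\dot\ell_\sigma(\gamma)=\sum_j\sum_{\beta\in\langle\gamma\rangle\backslash\bar\Gamma}\big(\chi_j(\beta^{-1}\gamma^+)-\chi_j(\beta^{-1}\gamma^-)\big)\big\langle X_j,\sigma(\beta)^{-1}A_\gamma\big\rangle .
\end{equation}
Exactly $n(\gamma)$ of the coefficients are nonzero.

In the coordinates of $v_j$, the line $A$ from $z$ to $z'$ satisfies
$$
\langle X_j,A\rangle=\frac{|z'|^2-|z|^2}{|z'-z|^2}.
$$
If $|z|\leq e^{-\eta/2}$ and $|z'|\geq e^{\eta/2}$, this lies between $\tanh(\eta/2)$ and $\coth(\eta/2)$. For $\sigma$ near $\rho$, the vectors $v_j$ are $(\eta/2)$-good and their shells divide $\partial F$ in the same way as for $\rho$. So every nonzero term of (\ref{derivative}) lies between these two numbers.

For $\sigma$ near $\rho$ we also have $1/2\leq\ell_\sigma/\ell_\rho\leq2$. By (\ref{count}), the field $6\coth(\eta/2)\,u$ satisfies (\ref{pinch}), with $C$ independent of $\rho$.
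\end{proof}

\begin{thm}\label{lengthening}
There is a continuous family of maps $\Phi_t:\Zc\to\Zc$, $t\geq0$, such that $\Phi_0={\rm id}$ and $\ell_{\Phi_t(\sigma)}\geq e^t\ell_\sigma$ on $F$.
\end{thm}

\begin{proof}
Condition (\ref{pinch}) is convex and invariant under conjugation. The group $\Mob$ acts properly on convex cocompact representations, because it acts properly on triples of distinct points of $S^3$. By a partition of unity and averaging, there is a smooth $\Mob$-invariant vector field that satisfies (\ref{pinch}) on an invariant neighborhood of $\Zc$. Lengths increase along its trajectories, so by Lemma \ref{cyclic} a trajectory that starts in $\Zc$ stays there.

Suppose that such a trajectory $\sigma_t$ has a finite maximal time $t_*$. By (\ref{pinch}), each $\ell_{\sigma_t}(\gamma)$ is bounded. A sequence of representations of a finitely generated group in ${\rm Isom}(\Hy)$, along which every translation length is bounded, subconverges after conjugation \cite{Be}, \cite{Pau}. So there are times $t_i\to t_*$ and conjugates $\sigma_i$ of $\sigma_{t_i}$ that converge on $F$. The limit satisfies (\ref{lower}), so the maps $\xi_{\sigma_i}$ converge.

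The identity $\sigma_i(h)\circ\xi_{\sigma_i}=\xi_{\sigma_i}\circ h$ then shows that $\sigma_i(h)$ is bounded for each $h\in\Gamma$. The restrictions to $\Gamma^0$ are conjugate to each other and fix a bounded sequence of points. Hence the $\sigma_i$ subconverge to an element of $\Zc$. Near this element the flow exists for a uniform time. By invariance, $\sigma_t$ extends beyond $t_*$, a contradiction. So the flow is defined for all $t\geq0$, and (\ref{pinch}) gives the inequality.
\end{proof}

\section{Necks}\label{necks}

Let $\sigma$ be convex cocompact with $\delta(\sigma)<1$. A {\it neck} is an unordered partition $\nu$ of $\Lambda_\sigma$ into two nonempty closed sets $\Lambda^\pm$ whose convex hulls are at a positive distance $\mu$. We call $\mu$ the {\it modulus} of $\nu$. It is realized by a unique segment, which varies continuously with $\sigma$ if $\nu$ is regarded as a partition of $\partial F$.

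Choose coordinates in which this segment lies on the line $(0,\infty)$, with its midpoint at height one. Then $\Lambda^-\subset\{|z|\leq e^{-\mu/2}\}$ and $\Lambda^+\subset\{|z|\geq e^{\mu/2}\}$. For $0<r<\mu/2$ we set
$$
N_\nu(r)=\{e^{-r}\leq|z|\leq e^r\}\subset\Omega_\sigma .
$$
This set is conformal to $S^2\times[-r,r]$, canonically up to $O(3)\times\{\pm1\}$. Its {\it central sphere} is $\{|z|=1\}$.

\begin{lem}\label{disjoint}
If $\nu$ and $\nu'$ are distinct necks of modulus at least $2r+8$, then $N_\nu(r)\cap N_{\nu'}(r)=\emptyset$. Such necks form finitely many $\Gamma$-orbits.
\end{lem}

\begin{proof}
There are points $p,q$ in one part of $\nu$ that lie in different parts of $\nu'$. Take $y$ in the other part of $\nu$. After renaming, $q$ and $y$ lie in the same part of $\nu'$. Suppose that $z\in N_\nu(r)\cap N_{\nu'}(r)$, and consider the conformal invariant
$$
Q=\frac{|p-z|\,|q-y|}{|p-q|\,|z-y|}.
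$$
In suitable coordinates for $\nu'$ we have $|p|,|z|\leq e^r$ and $|q|,|y|\geq e^{r+4}$. Hence $Q\leq4e^{-4}(1-e^{-4})^{-2}<1$. In suitable coordinates for $\nu$ we have $|p|,|q|\leq e^{-r-4}$, $e^{-r}\leq|z|\leq e^r$ and $|y|\geq e^{r+4}$. Hence
$$
Q\geq\frac{e^4-1}{2}\cdot\frac{1-e^{-4}}{1+e^{-4}}>1,
$$
a contradiction.

Consequently, two such necks cannot have nearly the same midpoint and direction. The midpoints lie in the convex hull of $\Lambda_\sigma$, on which $\Gamma$ acts cocompactly. This gives the second assertion.
\end{proof}

We say that a set of necks {\it fills} if the two fixed points of each $\gamma\in F\setminus\{1\}$ are separated by one of them.

\begin{lem}\label{filling}
Let $\mathcal N$ be a $\Gamma$-invariant set of necks of modulus at least $2r+8$ that fills. Then the central spheres are locally finite in $\Omega_\sigma$. They cut it into relatively compact pieces, each with at most $2k$ boundary spheres.
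\end{lem}

\begin{proof}
Local finiteness follows from Lemma \ref{disjoint} and properness. The stabilizer in $F$ of a piece $W$ acts cocompactly on its closure in $\Omega_\sigma$. If it contained some $\gamma\neq1$, both fixed points of $\gamma$ would lie in the closure of $W$ in $S^3$, and no central sphere could separate them. So the stabilizer is trivial, and $W$ is relatively compact.

Thus $F$ acts freely on the dual tree. The tree has no leaves, since there are limit points on both sides of each sphere. The valences in the quotient graph satisfy $\sum({\rm val}-2)=2k-2$, so none exceeds $2k$.
\end{proof}

\begin{lem}\label{systole}
Given $a$ and $\mu$, there is $L$ with the following property. If $\sigma$ satisfies (\ref{lower}) and $\ell_\sigma\geq L$ on $F\setminus\{1\}$, then the necks of modulus at least $\mu$ fill.
\end{lem}

\begin{proof}
Take a taut tree. An edge $e$ divides it into subtrees $T^\pm$, whose ends give a partition $\Lambda^\pm$ of the limit set. By Proposition \ref{taut} and the Morse lemma, any segment from $\tau(T^-)$ to $\tau(T^+)$ passes at a bounded distance from both ends of $\tau(e)$. Moreover, the convex hull of $\Lambda^\pm$ lies in a bounded neighborhood of $\tau(T^\pm)$. So if $|e|$ is large, the partition is a neck of modulus at least $|e|-O(1)$, where the bound depends only on $k$ and $a$.

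The axis of $\gamma\in F\setminus\{1\}$ projects to a subgraph of $T/F$ that contains an embedded cycle. The numbers $|e|$ along this cycle add up to at least $L$. Hence the axis contains an edge with $|e|\geq L/(3k-3)$, and the neck of this edge separates the fixed points of $\gamma$.
\end{proof}

\section{Proof of the Main Results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{general}]
The space $\Cs_s$ is nonempty by Lemma \ref{existence}, Proposition \ref{carrier} and Lemma \ref{long}. It is an absolute neighborhood retract, so it suffices to prove that every map $S^n\to\Cs_s$, $x\mapsto c_x$, is null-homotopic. The last assertion will then follow from Corollary \ref{product}. Fix $m$ with $sm>\log2k$, and put $r=(n+1)(m+3)$.

The holonomies of the $c_x$ lie in $\Zc$ for some $a>0$ and $s_0<s$. Apply Theorem \ref{lengthening} for a long time, and lift the deformation by Proposition \ref{bundle}. By Lemma \ref{systole}, we may then assume that the necks of modulus at least $2r+9$ fill for every $x$. We regard the sets $N_\nu(r)$ as subsets of $\tM$ through the developing maps.

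{\it Claim 1.} There are finitely many compact sets $O_\alpha$ whose interiors cover $S^n$, and continuous families of collared systems $\Psi_\alpha^i(x)$, for $x\in O_\alpha$ and $0\leq i\leq n$, such that:
\begin{itemize}
\item[1)] $\Psi_\alpha^i(x)$ has length $m$ and valence at most $2k$,
\item[2)] its collars extend to disjoint embeddings of $S^2\times[-1,m+1]$ that are conformal for $c_x$,
\item[3)] the way in which $\Gamma$ permutes the collars, including the elements of $O(3)$ involved, does not depend on $x\in O_\alpha$,
\item[4)] the extended collars of $\Psi_\alpha^i(x)$ and $\Psi_\beta^j(x)$ are disjoint if $i\neq j$.
\end{itemize}

Given $x_\alpha$, take all its necks of modulus at least $2r+9$. They form finitely many orbits, so they remain necks of modulus at least $2r+8$ on a neighborhood $O_\alpha$. They still fill, since this is a property of partitions of $\partial F$. In each $N_\nu(r)=S^2\times[-r,r]$, take as extended collars the two components of
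$$
\{\,i(m+3)+1\leq|t|\leq(i+1)(m+3)\,\},
$$
oriented away from the central sphere.

Lemmas \ref{disjoint} and \ref{filling} give (1), (2) and (4). The stabilizer of a collar acts on $S^2$ through a homomorphism to $O(3)$ that varies continuously with $x$. Nearby homomorphisms of a compact group are conjugate, so after shrinking $O_\alpha$ we can rotate the parametrizations continuously to obtain (3).

{\it Claim 2.} After a homotopy, there is a labelled triangulation $K$ of $S^n$ such that each $\Psi_v$ has length $m$ and valence at most $2k$, and $c_x\in\Ac(\Psi_v)$ for all $x$ in the closed barycentric star of $v$.

Let $K$ be the barycentric subdivision of a very fine triangulation, and let $i(v)$ be the dimension of the simplex with barycenter $v$. Adjacent vertices have different values of $i$. Choose $\alpha(v)$ so that $O_{\alpha(v)}$ contains the closed star of $v$ in $K$. Put $\Psi_v(x)=\Psi^{i(v)}_{\alpha(v)}(x)$ and $\Psi_v=\Psi_v(v)$. By (4) and uniform continuity, if $K$ is fine enough then the extended collars of $\Psi_v$ and $\Psi_w$ are disjoint for adjacent $v,w$. Also, $\Psi_v(x)$ is as $C^1$-close to $\Psi_v$ as we wish on the star of $v$.

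By (3), there is a $C^1$-small $\Gamma$-invariant vector field $\zeta_{v,x}$, continuous in $x$ and supported in the extended collars of $\Psi_v$, such that $\exp\zeta_{v,x}$ takes each collar $\psi$ of $\Psi_v$ to the corresponding collar of $\Psi_v(x)$, as parametrized maps. Let $\lambda_v:S^n\to[0,1]$ be continuous, equal to one on the barycentric star of $v$, and supported in the open star of $v$. For each $x$, the nonzero fields $\lambda_v(x)\zeta_{v,x}$ have disjoint supports. Hence
$$
\theta_{x,t}=\exp\Big(t\sum_v\lambda_v(x)\zeta_{v,x}\Big),\qquad0\leq t\leq1,
$$
is a family of diffeomorphisms that commute with $\Gamma$. The homotopy $\theta_{x,t}^*c_x$ proves the claim.

By Lemma \ref{surgery}, $K$ is contained in a contractible labelled complex $\hat K$. We take the new collars so long that Lemma \ref{long} applies to all the labels. For a simplex $\Delta$ of $\hat K$, put
$$
\Ac(\Delta)=\bigcap_{v\in\Delta}\Ac(\Psi_v)\subset\Cs_s .
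$$
The union of the $\Psi_v$, $v\in\Delta$, is a collared system. So $\Ac(\Delta)$ is nonempty and weakly contractible by Proposition \ref{carrier}.

We now extend $x\mapsto c_x$ over the barycentric subdivision of $\hat K$, so that each simplex $\Delta_0\subset\dots\subset\Delta_p$ is mapped into $\Ac(\Delta_0)$. This condition holds on $K$ by Claim 2. Since $\Ac(\Delta_1)\subset\Ac(\Delta_0)$, the extension can be made by induction on $p$. Thus the map factors through a contractible complex.
\end{proof}

\begin{proof}[Proof of part (a) of the Main Theorem]
If $\pi_1(M)$ is not virtually cyclic, apply Theorem \ref{general} with $G$ trivial. Otherwise $M$ is a spherical space form, $S^2\times S^1$ or $\re P^3\#\re P^3$, and we argue as in \cite{De}.

By \cite[Theorem 1.2]{BK}, the metrics on $M$ that are locally isometric to the unit sphere or to the unit cylinder $S^2\times\re$ form a contractible space. The map from this space to the space of conformal classes of metrics in $\Rc(M)$ has a continuous section. If $\pi_1(M)$ is finite, the section is given by the barycenter, as in Lemma \ref{sphere}. If it is infinite, Theorem \ref{uniformization} shows that $\tM$ is conformal to $S^3$ minus two points, and we take the unique cylindrical metric of radius one. So the space of classes is contractible. The proof of Corollary \ref{product} shows that $\Rc(M)$ is contractible too.
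\end{proof}

\section{Applications to the moduli space}\label{applications}

In this section $\Rp(M)\neq\emptyset$, the group $\pi$ is not virtually cyclic, and $\Cs=\Cs_{1/2}(M,\{1\})$.

Let $H$ be a compact Lie group. A metrizable $H$-space $Y$ is an {\it $H$-ANE} if every equivariant map to $Y$ from a closed invariant subset of a metrizable $H$-space extends equivariantly to a neighborhood. It is an {\it $H$-AE} if the map always extends to the whole space. We use the following facts (see \cite{JS} and \cite{Mu}).
\begin{itemize}
\item[1)] A Fr\'echet space with a continuous linear action is an $H$-ANE. Invariant open subsets, equivariant retracts and finite products of $H$-ANEs are $H$-ANEs.
\item[2)] A metrizable $H$-space covered by invariant open $H$-ANEs is an $H$-ANE. If $S$ is an $H'$-ANE for a closed subgroup $H'$, then $H\times_{H'}S$ is an $H$-ANE.
\item[3)] An $H$-ANE is an $H$-AE if the fixed set of every closed subgroup is nonempty and contractible.
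\end{itemize}

\begin{lem}\label{local}
If a compact group $H\subset\Diff(M)$ fixes $c\in\Cs$, then $c$ has an invariant neighborhood in $\Cs$ that is an $H$-ANE.
\end{lem}

\begin{proof}
Let $\Gamma$ be the group of lifts of $H$. Use a developing map of $c$ to identify $\tM$ with $\Omega\subset S^3$ and $\Gamma$ with a subgroup of $\Mob$. The group $\Gamma^0$ is trivial or consists of the rotations about a circle, and that circle meets $\Omega$. So $\pi$ acts freely on $I=\Gamma/\Gamma^0$, with finitely many orbits.

Consider the pairs $(\sigma,b)$, where $\sigma\in\Hom(\pi,\Mob)$ and $b:I\to\Mob$ satisfies
$$
b(\gamma i)\,\gamma=\sigma(\gamma)\,b(i)\qquad(\gamma\in\pi,\ i\in I).
$$
Let $\mathcal B$ be the manifold of these pairs modulo $(\sigma,b)\sim(g\sigma g^{-1},gb)$, $g\in\Mob$. An element $h\in\Gamma$ acts by replacing $\sigma(\gamma)$ with $\sigma(h^{-1}\gamma h)$ and $b(i)$ with $b(h^{-1}i)h^{-1}$. The subgroup $\pi$ acts trivially on $\mathcal B$. So $H$ acts smoothly on $\mathcal B$, and it fixes the point $\beta_0$ given by the inclusion and $b\equiv1$.

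Near $\beta_0$, the manifolds $\Omega_\sigma/\sigma(\pi)$ form a smooth $H$-equivariant bundle with central fiber $M$. Choose a ball $B$ about $\beta_0$ on which $H$ acts linearly, and trivialize the bundle over $B$ by radial transport along an invariant connection. This gives an $H$-map $B\to\Cs$, $\beta\mapsto c_\beta$, with $c_{\beta_0}=c$.

Conversely, let $c'$ be near $c$, with developing map $\dev'$ near the inclusion and holonomy $\sigma$. Fix a $\Gamma^0$-invariant compact domain $W\subset\Omega$. For $i$ in a set of representatives of $I/\pi$, let $b(i)$ be the M\"obius map near the identity for which $b(i)^{-1}\dev'$ is closest to the inclusion in $L^2(iW)$. Here we use a $\Gamma$-invariant metric on $\Omega$. By the implicit function theorem, $b(i)$ is locally unique and depends continuously on $c'$. Extend $b$ to $I$ by the relation above; it has the same minimizing property for every $i$.

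The class $\beta(c')\in B$ of $(\sigma,b)$ does not depend on the choice of $\dev'$. Through the trivialization, $\dev'$ descends to a diffeomorphism $f(c')$ of $M$ near the identity, and $c'=f(c')^*c_{\beta(c')}$. Both $\beta$ and $f$ are $H$-equivariant, where $H$ acts on $\Diff(M)$ by conjugation.

Thus a neighborhood of $c$ is an equivariant retract of an open subset of $B\times\Diff(M)$ near $(\beta_0,{\rm id})$. The exponential map of an invariant metric identifies this set with an open subset of a Fr\'echet space with a linear action.
\end{proof}

\begin{prop}\label{extensor}
For every compact Lie group $H\subset\Diff(M)$, the spaces $\Rp(M)$ and $\Rc(M)$ are $H$-AEs.
\end{prop}

\begin{proof}
The space $\Rp(M)$ is open in a Fr\'echet space with a linear action. Its fixed sets are nonempty and contractible by \cite[Theorem 1.1]{CL}. So it is an $H$-AE.

Let $c\in\Cs$ have stabilizer $H'$ in $H$. The slice theorem gives an invariant neighborhood of $c$ with an $H$-map $p$ to $H/H'$; let $S$ be the fiber through $c$. Choose a local section $q$ of $H\to H/H'$ through the identity that is equivariant for conjugation by $H'$. Then $c'\mapsto q(p(c'))^{-1}c'$ is an $H'$-equivariant retraction onto $S$ near $c$. By Lemma \ref{local}, after shrinking $S$ it is an $H'$-ANE. So $H\times_{H'}S$ is an $H$-ANE neighborhood of $c$, and $\Cs$ is an $H$-ANE.

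If the volume density is $H$-invariant, the homeomorphism $\Rc(M)\cong\Cs\times\mathcal P$ of Corollary \ref{product} is $H$-equivariant. Hence $\Rc(M)$ is an $H$-ANE. Its fixed sets are nonempty and contractible by Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of part (b) of the Main Theorem]
By Ebin's slice theorem \cite{Eb}, $\Rp(M)$ is covered by invariant open sets of the form $\Diff(M)\times_HS$, with $H$ a compact Lie group. The orbit space is separable and metrizable. So there is a countable, locally finite cover by closed invariant sets $B_j$, each contained in one of these open sets.

An equivariant map on $B_j$ is the same as an $H$-map on $B_j\cap S$. By Proposition \ref{extensor} and induction on $j$, every equivariant map from a closed invariant subset of $\Rp(M)$ to $\Rp(M)$ or to $\Rc(M)$ extends equivariantly to all of $\Rp(M)$. The same holds with $\Rp(M)\times[0,1]$ as the domain.

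The subspace $\Rc(M)$ is closed, being defined by the vanishing of the Cotton tensor. Extend its identity map to an equivariant retraction $\mathfrak r:\Rp(M)\to\Rc(M)$. Now consider the map to $\Rp(M)$ that is the identity on $\Rp(M)\times\{0\}$, equals $\mathfrak r$ on $\Rp(M)\times\{1\}$, and is the projection on $\Rc(M)\times[0,1]$. Any equivariant extension of it to $\Rp(M)\times[0,1]$ is the required deformation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
By part (b), $\Rp(M)/\Diff(M)$ deformation retracts onto $\Rc(M)/\Diff(M)$. For $c\in\Cs$, let $\hat g_c$ be the metric that Nayatani \cite{Na} builds from the Patterson--Sullivan measure, scaled to have volume one. It has positive scalar curvature because $\delta<1/2$. The measure is unique up to scale \cite{Su1}, so $\hat g_c$ depends continuously on $c$ and is natural under diffeomorphisms.

The homotopy $u^4\hat g_c\mapsto((1-t)u+t)^4\hat g_c$ preserves positive scalar curvature. It retracts $\Rc(M)$ equivariantly onto a copy of $\Cs$.

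Finally, the space of developing maps projects openly onto $\Cs$ and onto its set of holonomies, by the proof of Proposition \ref{bundle}. Two classes are diffeomorphic exactly when their holonomy groups are conjugate. Hence $\Cs/\Diff(M)$ is homeomorphic to $\mathcal K(M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} R. Bamler and B. Kleiner. Ricci flow and contractibility of spaces of metrics. {\em arXiv:1909.08710}, 2019.

\bibitem{Be} M. Bestvina. Degenerations of the hyperbolic space. {\em Duke Math. J.}, 56:143--161, 1988.

\bibitem{BBS} R. Boyd, C. Bregman and J. Steinebrunner. Moduli spaces of 3-manifolds with boundary are finite. {\em arXiv:2404.12748}, 2024.

\bibitem{CaL} A. Carlotto and C. Li. Constrained deformations of positive scalar curvature metrics, II. {\em arXiv:2107.11161}, 2021.

\bibitem{CL} T.-K. A. Chow and Y. Li. Equivariant 3-manifolds with positive scalar curvature. {\em arXiv:2109.12725}, 2021.

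\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos. G\'eom\'etrie et th\'eorie des groupes. {\em Lecture Notes in Math.}, 1441, Springer, 1990.

\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel. Margulis spacetimes via the arc complex. {\em Invent. Math.}, 204:133--193, 2016.

\bibitem{De} J. Deng. Locally conformally flat manifolds with positive scalar curvature: Kleinian groups, moduli spaces, and Euclidean rigidity. {\em arXiv:2609.02267}, 2026.

\bibitem{DL} J. Dinkelbach and B. Leeb. Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds. {\em Geom. Topol.}, 13:1129--1173, 2009.

\bibitem{DE} A. Douady and C. Earle. Conformally natural extension of homeomorphisms of the circle. {\em Acta Math.}, 157:23--48, 1986.

\bibitem{Eb} D. Ebin. The manifold of Riemannian metrics. {\em Proc. Sympos. Pure Math.}, 15:11--40, 1970.

\bibitem{Ha} A. Hatcher. Homological stability for automorphism groups of free groups. {\em Comment. Math. Helv.}, 70:39--62, 1995.

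\bibitem{Ho} Y. Hou. Higher dimensional Kleinian groups of small Hausdorff dimension are classical Schottky groups II. {\em arXiv:2611.03335}, 2026.

\bibitem{Iz1} H. Izeki. Quasiconformal stability of Kleinian groups and an embedding of a space of flat conformal structures. {\em Conform. Geom. Dyn.}, 4:108--119, 2000.

\bibitem{Iz2} H. Izeki. Convex-cocompactness of Kleinian groups and conformally flat manifolds with positive scalar curvature. {\em Proc. Amer. Math. Soc.}, 130:3731--3740, 2002.

\bibitem{JS} I. James and G. Segal. On equivariant homotopy theory. {\em Lecture Notes in Math.}, 788:316--330, Springer, 1980.

\bibitem{KW} I. Kapovich and R. Weidmann. Freely indecomposable groups acting on hyperbolic spaces. {\em Internat. J. Algebra Comput.}, 14:115--171, 2004.

\bibitem{Ku} N. Kuiper. On conformally-flat spaces in the large. {\em Ann. of Math.}, 50:916--924, 1949.

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau. The positive mass theorem with arbitrary ends. {\em J. Differential Geom.}, 128:257--293, 2024.

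\bibitem{Ma} F. C. Marques. Deforming three-manifolds with positive scalar curvature. {\em Ann. of Math.}, 176:815--863, 2012.

\bibitem{MY} W. Meeks and S.-T. Yau. Topology of three dimensional manifolds and the embedding problems in minimal surface theory. {\em Ann. of Math.}, 112:441--484, 1980.

\bibitem{Mu} M. Murayama. On $G$-ANR's and their $G$-homotopy types. {\em Osaka J. Math.}, 20:479--512, 1983.

\bibitem{Na} S. Nayatani. Patterson--Sullivan measure and conformally flat metrics. {\em Math. Z.}, 225:115--131, 1997.

\bibitem{Pal} R. Palais. Homotopy theory of infinite dimensional manifolds. {\em Topology}, 5:1--16, 1966.

\bibitem{Pau} F. Paulin. Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels. {\em Invent. Math.}, 94:53--80, 1988.

\bibitem{Pe} G. Perelman. Ricci flow with surgery on three-manifolds. {\em arXiv:math/0303109}, 2003.

\bibitem{Ra} F. Raymond. Classification of the actions of the circle on 3-manifolds. {\em Trans. Amer. Math. Soc.}, 131:51--78, 1968.

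\bibitem{SY} R. Schoen and S.-T. Yau. Conformally flat manifolds, Kleinian groups and scalar curvature. {\em Invent. Math.}, 92:47--71, 1988.

\bibitem{So} J. Souto. The rank of the fundamental group of certain hyperbolic 3-manifolds fibering over the circle. {\em Geom. Topol. Monogr.}, 14:505--518, 2008.

\bibitem{Su1} D. Sullivan. The density at infinity of a discrete group of hyperbolic motions. {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 50:171--202, 1979.

\bibitem{Su2} D. Sullivan. Quasiconformal homeomorphisms and dynamics II: structural stability implies hyperbolicity for Kleinian groups. {\em Acta Math.}, 155:243--260, 1985.

\bibitem{Th} W. Thurston. Minimal stretch maps between hyperbolic surfaces. {\em arXiv:math/9801039}, 1998.

\end{thebibliography}

\end{document}
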